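\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\declaretheorem[name=Claim,sibling=theorem]{claim}
\newenvironment{claimproof}
  {\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lhd$}}
  {\end{proof}}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\mst}{\mathsf{mst}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}

\title{Approximating TSP on Minor-Free Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2005, Klein gave a linear-time approximation scheme for the traveling salesperson problem (TSP) on edge-weighted planar graphs.
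Demaine, Hajiaghayi, and Kawarabayashi [STOC~2011] and Borradaile, Le, and Wulff-Nilsen [FOCS~2017] extended his framework to graphs excluding a fixed minor, but only with a polynomial running time.

We obtain linear time for every excluded minor: For all fixed $H$ and $\eps > 0$, a $(1+\eps)$-approximate tour of an edge-weighted $n$-vertex $H$-minor-free graph can be found deterministically in time $\OO(n)$.
The main step is an algorithm that, given such a graph and an integer $k$, finds in time $2^{\OO(k^4)} n$ a set of edges that has at most a $1/k$ fraction of the total weight and whose contraction leaves a graph of treewidth $\OO(k)$.
The same algorithm yields a linear-time approximation scheme for the minimum-weight $\kappa$-edge-connected spanning multi-subgraph problem.
\end{abstract}

\section{Introduction}
\label{sec:intro}
In the traveling salesperson problem (TSP) we are given a connected graph with edge weights, and we look for a \emph{tour}, that is, a closed walk through all vertices, of minimum weight.
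The problem is APX-hard in general, so a long line of work has searched for the graph classes on which it can be approximated within a factor of $1+\eps$ for every $\eps>0$.
For planar graphs, such approximation schemes were found by Grigni, Koutsoupias, and Papadimitriou~\cite{GKP95} for unit weights and by Arora, Grigni, Karger, Klein, and Woloszyn~\cite{AGKKW98} for arbitrary weights.
Klein~\cite{Klein08} then gave a scheme that runs in linear time for every fixed $\eps$.

Klein's algorithm has three steps.
First, it replaces the graph by a \emph{light spanner}, a subgraph that nearly preserves distances and weighs at most a constant times the optimum.
Second, it \emph{contracts} a small fraction of the weight so that the treewidth becomes bounded.
Third, it solves the contracted instance by dynamic programming and lifts the tour back.
This framework was carried over to graphs of bounded genus~\cite{DHM10,BDT14}, and then to graphs excluding a fixed minor $H$.
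For the latter, Demaine, Hajiaghayi, and Kawarabayashi~\cite{DHK11} supplied the second step with their contraction decomposition theorem, and obtained the first polynomial-time approximation scheme.
Borradaile, Le, and Wulff-Nilsen~\cite{BLW17} supplied the light spanner, which improved the running time to $2^{\mathrm{poly}(1/\eps)} n^{\OO(1)}$.

These extensions lost the linear running time.
Le and Solomon~\cite{LS23} restored it for the first step, and the third step takes linear time by standard methods.
The obstacle is the second step.
The known constructions of contraction decompositions of $H$-minor-free graphs~\cite{DHK11,BLL24} start from the Robertson--Seymour decomposition of the whole input.
That decomposition can be computed in quadratic time~\cite{GKR13}, and by a very recent result of Hajiaghayi and JafariRaviz~\cite{HJ26} in time $n^{1+o(1)}$, but the constructions then need further work to pass from the torsos back to the graph.
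To our knowledge, no linear-time or even near-linear-time approximation scheme for TSP on weighted $H$-minor-free graphs was known.

We show that Klein's linear running time can be achieved for every excluded minor.

\begin{restatable}{theorem}{tspthm}
\label{thm:tsp}
For every graph $H$ and every $\eps>0$, there is a deterministic algorithm that, given a connected $n$-vertex $H$-minor-free graph with positive edge weights, in time $\OO(n)$ returns a tour of weight at most $1+\eps$ times the minimum.
\end{restatable}

Theorem~\ref{thm:tsp} rests on the following linear-time algorithm for the contraction step.
Here $w(G)$ is the total weight of the edges of $G$, and the hidden constants depend only on $H$.

\begin{restatable}{theorem}{contrthm}
\label{thm:contr}
For every graph $H$, there is a deterministic algorithm that, given a weighted $n$-vertex $H$-minor-free graph $G$ and an integer $k \ge 1$, in time $2^{\OO(k^4)} n$ returns a set $Z \subseteq E(G)$ with $w(Z) \le w(G)/k$ and $\tw(G/Z) = \OO(k)$.
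\end{restatable}

The theorem of~\cite{DHK11} partitions $E(G)$ into $k$ sets so that contracting any one of them gives treewidth $\OO(k)$, and approximation schemes use the lightest of these sets.
Theorem~\ref{thm:contr} returns a single set with the same guarantees; it does not return the partition.
The faster algorithm also has a worse dependence on $\eps$.
If the spanner weighs $L$ times the minimum spanning tree, then the second and third steps of our scheme take time $2^{\OO((L/\eps)^4)} n$, whereas the exponent in~\cite{BLW17} is $\OO(L/\eps)$.

Theorem~\ref{thm:contr} applies to other problems in Klein's framework as well.
As an example, consider the problem, studied in this setting in~\cite{DHM10}, of buying a minimum-weight multiset of edges that forms a $\kappa$-edge-connected multigraph on all vertices.

\begin{restatable}{corollary}{eccor}
\label{cor:ec}
For every graph $H$, integer $\kappa \ge 1$, and $\eps>0$, there is a deterministic algorithm that, given a connected $n$-vertex $H$-minor-free graph with positive edge weights, in time $\OO(n)$ returns a $\kappa$-edge-connected spanning multi-subgraph of weight at most $1+\eps$ times the minimum.
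\end{restatable}

\paragraph{Sketch of the proof.}
To prove Theorem~\ref{thm:contr}, we use the polynomial-time algorithm of~\cite{DHK11} as a black box, but run it only on small pieces of the graph.
Cutting a minor-free graph into small pieces with a small total boundary is not difficult.
The difficulty is to continue on what remains.
A piece would have to be replaced by a clique on its boundary, which destroys minor-freeness, and contracting an edge of that clique would have no sensible price.
Both problems disappear if the piece has only two boundary vertices, because then it can be replaced by one edge that stands for a shortest path.

Our main tool makes this case happen.
We show that in \emph{every} weighted graph with $t$ terminals, one can contract a $1/\ell$ fraction of the weight and mark $2^{\OO(\ell^4)} t$ vertices, including the terminals, so that each component of unmarked vertices has at most two marked neighbors.
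For trees, this is achieved without any contractions by the well-known least common ancestor closure.
For general graphs, we maintain a connected set that is close to every vertex, and look at the graph on coarser and coarser scales.
If the graph branches a lot on the current scale, then the connected set can be made substantially smaller, which cannot happen many times.
Otherwise the graph consists mostly of long path-like parts, and contracting a cheap cross-section near each of their ends cuts them off.

Applying this tool to every piece, with its boundary as the terminals, reduces $G$ to a minor that is much smaller and not heavier.
We repeat the reduction until little is left.
The number of rounds is not bounded by a function of $k$, so we have to keep the costs from accumulating.
For the contractions made by the tool, we let round $i$ spend only a $1/(4ki^2)$ fraction of the weight.
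This requires larger and larger pieces, but the graph shrinks quickly enough to pay for them.
The contractions made by the black box are charged to the weight that disappears when a component is replaced by a shortest path, so their costs telescope.

\section{Preliminaries}
We write $[n]$ for $\{1,\ldots,n\}$.
All algorithms are deterministic and run on a word-RAM with words of $\Omega(\log n)$ bits.
Edge weights are non-negative integers that fit in $\OO(1)$ words.
The graph $H$ is fixed throughout, and the $\OO$-notation may hide constants that depend on $H$.
It hides a dependence on $\eps$ or $\kappa$ only in Theorems~\ref{thm:tsp} and~\ref{thm:spanner} and in Corollary~\ref{cor:ec}.

\subsection{Graphs}
Graphs are undirected and simple unless stated otherwise.
A \emph{weighted} graph $G$ comes with edge weights $w$.
The weight of an edge set or a subgraph is the sum of the weights of its edges, and shortest paths in a weighted graph are shortest with respect to $w$.
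A vertex set $X$ is \emph{connected} if $G[X]$ is connected, and we identify a component with its vertex set when convenient.
The set of vertices outside $X$ with a neighbor in $X$ is $N(X)$.

For $Z \subseteq E(G)$, the graph $G/Z$ has one vertex for each component of $(V(G),Z)$, and two of its vertices are adjacent if $G$ has an edge between the two components.
We identify such an edge of $G/Z$ with a lightest edge of $G$ between the components.
With this convention $E(G/Z) \subseteq E(G)$, and $(G/Z)/Z'$ is isomorphic to $G/(Z \cup Z')$ for all $Z' \subseteq E(G/Z)$.
The graph $G/Z$ can be computed in linear time by radix sort.

We denote the treewidth of $G$ by $\tw(G)$, and refer to~\cite{book} for the definition.
We use that taking minors does not increase treewidth, and that every clique is contained in some bag of every tree decomposition.

\subsection{Minor-free graphs}
By a theorem of Mader~\cite{Mader67}, there is an integer $\alpha \ge 1$, depending only on $H$, so that $|E(G)| \le \alpha |V(G)|$ for every $H$-minor-free graph $G$.
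We also use the following two theorems.

\begin{theorem}[Reed and Wood~\cite{RW09}]
\label{thm:sep}
Given an $n$-vertex $H$-minor-free graph, one can find in time $\OO(n)$ a set of $\OO(n^{2/3})$ vertices whose deletion leaves components of at most $2n/3$ vertices.
\end{theorem}

\begin{theorem}[Demaine, Hajiaghayi, and Kawarabayashi~\cite{DHK11}]
\label{thm:dhk}
There is an integer $c \ge 1$, depending only on $H$, with the following property.
Given an $n$-vertex $H$-minor-free graph $G$ and an integer $k \ge 2$, one can in time $(n+k)^{\OO(1)}$ partition $E(G)$ into possibly empty sets $Z_1,\ldots,Z_k$ so that $\tw(G/Z_i) \le ck$ for all $i \in [k]$.
\end{theorem}

The constants $\alpha$ and $c$ keep these meanings for the rest of the paper.

\section{Closing a set of terminals}
\label{sec:closure}
The two lemmas of this section hold for all graphs, and their constants are absolute.
We begin with the unweighted case.
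A vertex set $X$ of a graph $Q$ is \emph{closed} if every component of $Q-X$ has neighbors in at most two components of $Q[X]$.

The proof of the first lemma uses the classical fact that a connected graph either has a spanning tree with many leaves or consists of few long paths; see Kleitman and West~\cite{KW91}.
We prove the version that we need.
A similar distinction between branching and path-like clusters appears in the analysis of light spanners~\cite{CW18,BLW17}.

\begin{lemma}
\label{lem:closed}
There are an integer $c_1$ and an algorithm that, given an $n$-vertex graph $Q$, a set $T \subseteq V(Q)$, and an integer $k \ge 2$, in time $(n+k)^{\OO(1)}$ returns a closed set $X \supseteq T$ with
\[ |X| \le n/k + 2^{c_1 k^3} |T|. \]
\end{lemma}
\begin{proof}
We treat the components of $Q$ separately, and take no vertices from components that are disjoint from $T$.
So assume that $Q$ is connected and $T \neq \emptyset$.
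Let $p = 127k$.

A \emph{backbone of radius $r$} is a connected set $B \subseteq V(Q)$ so that every vertex of $Q$ is at distance at most $r$ from $B$.
Given a backbone $B$ of radius $r \ge 1$, let $h = 4p^2 r$.
We describe a polynomial-time step that finds either
\begin{enumerate}
\item[(a)] a backbone $B'$ of radius $7h$ with $|B'| \le |B| - n/(2p^2)$, or
\item[(b)] a closed set $X \supseteq T$ with $|X| \le n/k + 31ph|T|$.
\end{enumerate}
This suffices for the lemma.
Indeed, we start from $B = V(Q)$ and $r=1$ and repeat the step until (b) occurs.
Outcome (a) occurs at most $2p^2$ times, and each time multiplies $r$ by $28p^2$.
Hence at the end $31ph \le p^{\OO(p^2)} \le 2^{c_1k^3}$ for a suitable $c_1$.

If $|B| < h$, we let $X$ consist of $B$ and a shortest path from each vertex of $T$ to $B$.
This set is connected, and thus closed, and it has at most $h + r|T|$ vertices.
This gives (b), so from now on assume $|B| \ge h$.

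\medskip\noindent\emph{Clusters and cells.}
Greedily choose a maximal family of disjoint connected $h$-element subsets of $B$, and fix a \emph{center} in each of them.
By maximality, every vertex of $B$ is at distance less than $h$ in $Q[B]$ from one of these subsets.
A breadth-first search in $Q[B]$, in which each vertex joins the part of its parent, extends the subsets to a partition of $B$ into connected \emph{clusters}.
A second breadth-first search, from $B$ in $Q$, extends the clusters to a partition of $V(Q)$ into connected \emph{cells}.
Each vertex is joined to its cluster by a path of length at most $r$ inside its cell.
It is therefore joined to its center by a path inside its cell of length at most $r + 2h-2$, which has at most $3h$ vertices.

Let $R$ be the graph whose nodes are the cells, two cells being adjacent if $Q$ has an edge between them.
It is connected and has at most $n/h$ nodes.
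Greedily choose a maximal family of node-disjoint subgraphs of $R$ isomorphic to $K_{1,3}$, which we call \emph{claws}.
Let $L_0$ consist of the nodes of the claws and the cells that intersect $T$, and let $L_i$ be the set of nodes at distance $i$ from $L_0$ in $R$.
By the maximality of the family,
\begin{equation}
\label{eq:degtwo}
\text{every node in $L_i$ with $i \ge 2$ has degree at most $2$ in $R$.}
\end{equation}
Take the edges of the claws, and for each $i \ge 1$ and each node in $L_i$ one edge to $L_{i-1}$.
These edges form a forest, which we extend to a spanning tree $S$ of $R$.
Let $x(v) = \max\{\deg_S(v)-2,\,0\}$ and $\lambda = \sum_{v \in V(R)} x(v)$.

\begin{claim}
\label{cl:layers}
For all $i \ge 0$ we have $|L_i| \le 9\lambda + 2|T|$.
\end{claim}
\begin{claimproof}
Each claw contains a node with $x(v) \ge 1$, so $|L_0| \le 4\lambda + |T|$.
For $i \ge 1$, each node of $L_i$ has an $S$-neighbor in $L_{i-1}$.
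It follows that
\[ |L_1| \le \sum_{v \in L_0} \deg_S(v) \le 2|L_0| + \sum_{v \in L_0} x(v), \]
and that for $i \ge 1$,
\[ |L_{i+1}| \le \sum_{v \in L_i} (\deg_S(v)-1) \le |L_i| + \sum_{v \in L_i} x(v). \]
Thus $|L_i| \le 2|L_0| + \lambda$ for all $i$.
\end{claimproof}

\begin{claim}
\label{cl:many}
If $\lambda h \ge n/p^2$, then we can achieve outcome (a).
\end{claim}
\begin{claimproof}
As $\lambda \ge 1$, the tree $S$ has exactly $\lambda+2$ leaves, and its other nodes form a non-empty subtree $S'$.
Let $B'$ consist of the clusters of the cells of $S'$ and, for each edge of $S'$, a path of length at most $2r+1$ between the two corresponding clusters.
Then $B'$ is connected, and
\[ |B'| \le |B| - \lambda h + 2r \cdot \frac{n}{h} \le |B| - \frac{n}{p^2} + \frac{n}{2p^2} = |B| - \frac{n}{2p^2}. \]
Each cell has diameter less than $6h$, and either belongs to $S'$ or is adjacent to a cell of $S'$.
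So every vertex is at distance at most $6h + r \le 7h$ from $B'$.
\end{claimproof}

\begin{claim}
\label{cl:few}
If $\lambda h < n/p^2$, then we can achieve outcome (b).
\end{claim}
\begin{claimproof}
Choose $j \in [p]$ so that the cells of $L_j$ contain at most $n/p$ vertices in total; the set $L_j$ may be empty.
Let $R_0 = R[L_0 \cup \dots \cup L_j]$.
We let $X$ consist of
\begin{itemize}
\item all vertices in the cells of $L_j$,
\item for each vertex of $T$, a path with at most $3h$ vertices that joins it to its center inside its cell,
\item the centers of all cells of $R_0$, and
\item for each edge of a maximal spanning forest of $R_0$, a path with at most $6h$ vertices that joins the centers of its two cells inside the union of these cells.
\end{itemize}
By Claim~\ref{cl:layers} we have $|V(R_0)| \le 2p(9\lambda+2|T|)$, and so
\[ |X| \le \frac{n}{p} + 3h|T| + 7h|V(R_0)| \le \frac{n}{p} + 126p\lambda h + 31ph|T| \le \frac{n}{k} + 31ph|T|. \]

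It remains to check that $X$ is closed.
By construction, $X$ is contained in the cells of $R_0$, and for each component $A$ of $R_0$ the set $X_A$ of vertices of $X$ in the cells of $A$ is connected.
Let $D$ be a component of $Q-X$.
The cells that intersect $D$ form a connected set in $R - L_j$.
Hence either all of them are in layers $L_i$ with $i<j$, or all of them are in layers with $i>j$.

In the first case, these cells and all cells adjacent to them belong to one component $A$ of $R_0$.
Then $N(D)$ is contained in the connected set $X_A$.

In the second case, these cells belong to one component $P$ of $R - V(R_0)$.
By~\eqref{eq:degtwo}, at most $2|P| - 2(|P|-1) = 2$ edges of $R$ leave $P$, and they end in $L_j$.
The cells of $P$ are disjoint from $X$, so $N(D)$ is contained in at most two cells of $L_j$.
Each of these is a connected subset of $X$.
\end{claimproof}

Claims~\ref{cl:many} and~\ref{cl:few} complete the description of the step.
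\end{proof}

Next we pass to weighted graphs.
It is essential that the bound on the number of components in the next lemma depends neither on the size of the graph nor on the weights.

\begin{lemma}
\label{lem:wclosed}
There are an integer $c_2$ and an algorithm that, given a weighted $n$-vertex graph $G$, a set $T \subseteq V(G)$, and an integer $\ell \ge 2$, in time $(n + 2^{\ell^4})^{\OO(1)}$ returns a subgraph $F$ of $G$ with $T \subseteq V(F)$ so that
\begin{itemize}
\item $w(F) \le w(G)/\ell$,
\item $F$ has at most $2^{c_2\ell^4}|T|$ components, and
\item every component of $G - V(F)$ has neighbors in at most two components of $F$.
\end{itemize}
\end{lemma}
\begin{proof}
As before, we may assume that $G$ is connected and $t = |T| \ge 1$.
Let $W = w(G)$.
If $W = 0$ we return $F = G$, so assume $W>0$.
Set
\[ p = 25\ell, \qquad C = 2^{c_1p^3}, \qquad \Lambda = pC, \qquad \tau_i = \frac{W}{t\Lambda^i} \quad (0 \le i \le p). \]
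The sets $\{e : \tau_i < w(e) \le \tau_{i-1}\}$ for $i \in [p]$ are disjoint.
We fix an $i \in [p]$ for which this set, denoted by $M$, has weight at most $W/p$, and write $\tau = \tau_i$.

Call an edge \emph{heavy} if its weight exceeds $\tau_{i-1}$.
There are at most $t\Lambda^{i-1}$ heavy edges.
Let $T'$ consist of $T$ and the endpoints of the heavy edges, so that $|T'| \le 3t\Lambda^{i-1}$.
Let $G'$ be $G$ without the heavy edges.
Since $G$ is connected, every component of $G'$ intersects $T'$.
Define $w'(e) = 0$ for $e \in M$ and $w'(e) = w(e)$ for the other edges of $G'$.
Then $w'(e) \le \tau$ for all $e \in E(G')$.

In each component of $G'$, take a closed walk that traverses every edge of a spanning tree twice.
Cut it into consecutive subwalks, ending the current subwalk as soon as its $w'$-weight reaches $\tau$.
We call the subgraphs traced by the subwalks \emph{patches}; an isolated vertex of $G'$ forms a patch by itself.
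The patches are connected, cover $V(G)$, and have $w'$-weight at most $2\tau$ each.
They need not be disjoint.
Their number is $\OO(n)$, and it is also at most $2W/\tau + |T'| \le 5t\Lambda^i$.

Let $Q$ be the graph on the patches in which two patches are adjacent if they share a vertex or are joined by an edge of $G'$.
For each vertex of $T'$, declare one patch containing it to be a terminal.
Lemma~\ref{lem:closed} with the parameter $p$ gives a closed set $X$ of $Q$ that contains the terminals and has size
\[ |X| \le \frac{5t\Lambda^i}{p} + C \cdot 3t\Lambda^{i-1} = \frac{8t\Lambda^i}{p}. \]
Let $F$ be the union of the patches in $X$, together with the following edges: For each edge of a maximal spanning forest of $Q[X]$ whose two patches are disjoint, we add one edge of $G'$ between them.
Then $T' \subseteq V(F)$, and the patches of any one component of $Q[X]$ lie in a single component of $F$.
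The number of components of $F$ is at most $|X| \le t\Lambda^p \le 2^{c_2\ell^4}t$ for a suitable $c_2$.
Its weight is
\[ w(F) \le w(M) + w'(F) \le \frac{W}{p} + 3\tau|X| \le \frac{25W}{p} = \frac{W}{\ell}. \]

Finally, let $D$ be a component of $G - V(F)$.
Because $T' \subseteq V(F)$, every edge with an endpoint in $D$ belongs to $G'$.
Hence the patches that intersect $D$ form a connected set in $Q$.
None of them is in $X$, so they belong to one component $D'$ of $Q-X$.
Every vertex of $N(D)$ lies in a patch from $X$, and this patch has a neighbor in $D'$.
As $X$ is closed, these patches belong to at most two components of $Q[X]$, and thus to at most two components of $F$.
\end{proof}

\section{Computing the contraction set}
\label{sec:contr}
The goal of this section is Theorem~\ref{thm:contr}.

\contrthm*

The first two lemmas cut a minor-free graph into small pieces with a small total boundary.
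Divisions of this kind go back to Frederickson~\cite{Fred87}, and were computed in linear time with the help of contractions in~\cite{HKRS97,TM09}.
We include proofs of the exact statements that we use.
To handle unbounded degrees, we follow Korhonen, Lokshtanov, and Saurabh~\cite[Section~3]{KLS26}: We set aside the vertices of high degree, contract connected parts of the rest, and group small components by their neighborhoods.

\begin{lemma}
\label{lem:shatter}
Given an $n$-vertex $H$-minor-free graph $G$ and an integer $s \ge 2$, one can find in time $\OO(n \log s)$ a set $S \subseteq V(G)$ with $|S| \le n/s$ so that every component of $G-S$ has $\OO(s^3)$ vertices.
\end{lemma}
\begin{proof}
We first give a \emph{slow algorithm} that has the same guarantees but runs in time $\OO(n \log n)$.
It deletes the separator of Theorem~\ref{thm:sep} from every component with more than $\rho$ vertices, until no such component is left.
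When a component with $N$ vertices is split, we charge $\OO(N^{-1/3})$ to each of its vertices.
The successive components containing a given vertex shrink by a factor of at least $3/2$, so the vertex is charged $\OO(\rho^{-1/3})$ in total.
This is at most $1/s$ for a suitable $\rho = \OO(s^3)$.

The fast algorithm is recursive.
If $n \le s$, it returns the empty set.
Otherwise, let $d = 6\alpha s$ and let $S_1$ be the set of vertices of degree more than $d$.
Then $|S_1| \le 2\alpha n/d = n/(3s)$.

We partition each component of $G - S_1$ that has at least $8$ vertices into connected parts of size between $8$ and $8d$.
To do so in linear time, we root a spanning tree and repeatedly cut off a lowest subtree with at least $8$ vertices.
Such a subtree has at most $7d+1$ vertices.
At most $7$ vertices are left at the root, and we add them to an adjacent part.
Let $G'$ be obtained from these components by contracting each part.
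It is $H$-minor-free and has at most $n/8$ vertices.

We call the algorithm on $G'$ with the parameter $s' = 3ds = 18\alpha s^2$, and let $S_2$ be the union of the parts that it returns.
Then $|S_2| \le 8d \cdot (n/8)/s' = n/(3s)$, and every component of $G - (S_1 \cup S_2)$ has $\OO(d s'^3) = \OO(s^7)$ vertices.
We run the slow algorithm with the parameter $3s$ on each of these components.
This takes time $\OO(n \log s)$ and deletes a set $S_3$ of at most $n/(3s)$ vertices.
We return $S_1 \cup S_2 \cup S_3$.
The final bound on the component sizes comes from the slow algorithm alone, so its constant does not grow with the depth of the recursion.

At depth $j$, the graph has at most $n/8^j$ vertices and the parameter $s_j$ satisfies $\log(18\alpha s_j) = 2^j \log(18\alpha s)$.
The total time is therefore $\sum_{j \ge 0} \OO(4^{-j} n \log s) = \OO(n \log s)$.
\end{proof}

\begin{lemma}
\label{lem:division}
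Given an $n$-vertex $H$-minor-free graph $G$ and an integer $s \ge 2$, one can find in time $\OO(n \log s)$ a set $S \subseteq V(G)$ and a partition $\cY$ of $V(G) \setminus S$ so that
\begin{itemize}
\item $N(Y) \subseteq S$ and $|Y \cup N(Y)| = \OO(s^4)$ for all $Y \in \cY$, and
\item $|S| + \sum_{Y \in \cY} |N(Y)| = \OO(n/s)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $S$ consist of the set from Lemma~\ref{lem:shatter} and all vertices of degree more than $s$.
Then $|S| = \OO(n/s)$.
We sort the components $C$ of $G-S$ into classes according to $N(C)$, which takes linear time by radix sort.
Within each class we collect the components into groups, closing the current group as soon as it has at least $s$ vertices.
Let $\cY$ be the resulting partition.
Each group $Y$ has $\OO(s^3)$ vertices, all of degree at most $s$.
This gives the first property.

The number of distinct non-empty neighborhoods $N(C)$ is $\OO(|S|)$, by the following standard argument.
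Start with the edgeless graph $J$ on $S$ and go through the components $C$.
Whenever $N(C)$ is not a clique of $J$, add one missing edge inside $N(C)$ to $J$.
The final graph $J$ is a minor of $G$, so at most $\alpha|S|$ components add an edge.
The neighborhoods of the other components are cliques of $J$.
Since $J$ is $2\alpha$-degenerate, it has at most $4^\alpha|S|$ non-empty cliques.

Each class has at most one group with fewer than $s$ vertices.
Hence the number $g$ of groups with a non-empty neighborhood is at most $n/s + \OO(|S|)$.
Keeping one component from each of these groups and contracting it gives a minor of $G$ with $|S|+g$ vertices and at least $\sum_{Y} |N(Y)|$ edges.
Thus $\sum_Y |N(Y)| \le \alpha(|S|+g) = \OO(n/s)$.
\end{proof}

We will apply Theorem~\ref{thm:dhk} to subgraphs that are afterwards replaced by a shortest path.
The weight of that path stays in the graph, so it must not be charged.
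The next lemma shows that ignoring the bridges takes care of this.

\begin{lemma}
\label{lem:charge}
Given a weighted $n$-vertex $H$-minor-free graph $D$ and an integer $k \ge 2$, one can find in time $(n+k)^{\OO(1)}$ a set $Z \subseteq E(D)$ so that $\tw(D/Z) \le ck$ and
\[ w(Z) \le \frac{2}{k}\bigl(w(D) - w(P)\bigr) \]
for every shortest path $P$ in $D$, including the paths with one vertex.
\end{lemma}
\begin{proof}
Delete the bridges of $D$.
For each component $A$ of the remaining graph, let $Z_A$ be the lightest of the $k$ sets that Theorem~\ref{thm:dhk} gives for $A$.
Let $Z = \bigcup_A Z_A$.
The graph $D/Z$ consists of the graphs $A/Z_A$ joined by bridges, so its treewidth is at most $ck$.

Let $P$ be a shortest path and $A$ a component as above.
After leaving $A$, the path $P$ cannot return, as it would have to use a bridge twice.
So if $P$ has edges in $A$, then they form a shortest path between two vertices of $A$.
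The graph $A$ is $2$-edge-connected, so by Menger's theorem it contains two edge-disjoint paths between these vertices.
Hence $w(E(A) \cap E(P)) \le w(A)/2$, which also holds if $P$ has no edges in $A$.
We get $w(Z_A) \le w(A)/k \le \frac{2}{k}\, w(E(A) \setminus E(P))$, and the lemma follows by summing over $A$.
\end{proof}

The following lemma describes one round of our algorithm.

\begin{lemma}
\label{lem:round}
There are positive integers $a$ and $b$, depending only on $H$, with the following property.
Suppose we are given a weighted $n$-vertex $H$-minor-free graph $G$ and integers $\ell \ge k \ge 2$, so that $n > s$ for $s = 2^{b\ell^4}$.
Then in time $\OO(s^a n)$ we can compute a weighted $H$-minor-free graph $G^*$, a set $Z_0 \subseteq E(G)$, and for each $e \in E(G^*)$ a set $\pi(e) \subseteq E(G)$ of weight $w(e)$, so that the sets $\pi(e)$ are pairwise disjoint and
\begin{enumerate}
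\item $|V(G^*)| \le n/s$ and $w(G^*) \le w(G)$,
\item $w(Z_0) \le \frac{1}{\ell}\, w(G) + \frac{2}{k}\bigl(w(G) - w(G^*)\bigr)$, and
\item for every $Z^* \subseteq E(G^*)$, the set $Z = Z_0 \cup \bigcup_{e \in Z^*} \pi(e)$ satisfies
\[ \tw(G/Z) \le \max\{\tw(G^*/Z^*),\ ck+2\}. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:division} with the parameter $s^2$ to obtain $S$ and $\cY$.
For $Y \in \cY$, let $G_Y$ be the subgraph of $G$ on $Y \cup N(Y)$ formed by the edges with an endpoint in $Y$.
These subgraphs are pairwise edge-disjoint and have $\OO(s^8)$ vertices each.
Apply Lemma~\ref{lem:wclosed} to $G_Y$, the terminals $N(Y)$, and the parameter $\ell$, and call the result $F_Y$.
Let $F$ be the union of all graphs $F_Y$ and the edgeless graph on $S$.

We have $w(F) \le w(G)/\ell$.
The number of components of $F$ is at most
\[ |S| + 2^{c_2\ell^4}\sum_{Y \in \cY} |N(Y)| = \OO\bigl(2^{c_2\ell^4} n/s^2\bigr), \]
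and we fix $b$ large enough that this is at most $n/s$.
Each component $D$ of $G - V(F)$ avoids $S$, so it is contained in some $Y \in \cY$.
Since $V(F) \cap V(G_Y) = V(F_Y)$, it is also a component of $G_Y - V(F_Y)$.
Thus $D$ has $\OO(s^8)$ vertices and has neighbors in at most two components of $F$.

Let $G' = G/E(F)$, and let $U \subseteq V(G')$ be the set of vertices that correspond to the components of $F$.
The components of $G'-U$ are exactly the components $D$ above, and each has at most two neighbors in $U$.
For each $D$, we make the following definitions.
\begin{itemize}
\item $E_D$ is the set of edges of $G'$ with an endpoint in $D$.
\item $Z_D$ is the set given by Lemma~\ref{lem:charge} for $G[D]$ and $k$.
\item If $D$ has two neighbors $u,v \in U$, then $P_D$ is the edge set of a shortest $u$-$v$ path among those that use only edges of $E_D$. Otherwise $P_D = \emptyset$.
\end{itemize}
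We build $G^*$ from $G'[U]$.
For each edge $e$ of $G'[U]$ we set $\pi(e) = \{e\}$.
For each $D$ with two neighbors $u,v$, we add an edge $e = uv$ of weight $w(P_D)$ and set $\pi(e) = P_D$.
Among parallel edges we keep only a lightest one.
The graph $G^*$ is a minor of $G$, so it is $H$-minor-free, and it has $|U| \le n/s$ vertices.
We set $Z_0 = E(F) \cup \bigcup_D Z_D$.

Since $w(G) \ge w(G') = w(G'[U]) + \sum_D w(E_D)$ and $w(G^*) \le w(G'[U]) + \sum_D w(P_D)$, we have
\begin{equation}
\label{eq:drop}
0 \le \sum_D \bigl(w(E_D) - w(P_D)\bigr) \le w(G) - w(G^*).
\end{equation}
This finishes the proof of the first property.
If $P_D \neq \emptyset$, then deleting $u$ and $v$ from this path leaves a shortest path of $G[D]$, and the two edges that are removed belong to $E_D \setminus E(G[D])$.
Therefore Lemma~\ref{lem:charge} gives $w(Z_D) \le \frac{2}{k}(w(E_D) - w(P_D))$, and it gives the same bound if $P_D = \emptyset$.
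The second property now follows from~\eqref{eq:drop}.

For the third property, let $G^+$ be obtained from $G/Z_0$ by adding the edges of $G^*$ that it does not already have.
Then $G^+/Z^*$ consists of $G^*/Z^*$ and the graphs $G[D]/Z_D$, and the neighborhood of each $G[D]/Z_D$ is a clique of $G^*/Z^*$ of size at most two.
Take an optimal tree decomposition of $G^*/Z^*$.
For each $D$, take an optimal tree decomposition of $G[D]/Z_D$, add its clique to all bags, and attach it to a bag of the former decomposition that contains the clique.
This shows that $\tw(G^+/Z^*) \le \max\{\tw(G^*/Z^*), ck+2\}$.
Now contract also the sets $\pi(e)$ for $e \in Z^*$.
Since $\pi(e)$ connects the endpoints of $e$, the edges of $Z^*$ identify no vertices beyond those identified by $Z$.
So the resulting graph contains $G/Z$ as a spanning subgraph.
Hence $G/Z$ is a minor of $G^+/Z^*$, which gives the third property.

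There are at most $n$ groups $Y$ and at most $n$ components $D$.
As $k \le 2^{\ell^4} \le s$, each of them is processed in time $s^{\OO(1)}$.
All other steps take time $\OO(n \log s)$.
Thus the running time is $\OO(s^a n)$ for a constant $a$.
\end{proof}

It remains to iterate Lemma~\ref{lem:round} with a suitable sequence of parameters.

\contrthm*
\begin{proof}
Let $k' = 4k$ and $\ell_i = k'i^2$ for $i \ge 1$.
Let $\sigma = 2^{bk'^4}$ and $s_i = 2^{b\ell_i^4} = \sigma^{i^8}$.
We start from $G_1 = G$ and write $n_i = |V(G_i)|$.
As long as $n_i > s_i$, we apply Lemma~\ref{lem:round} to $G_i$ with the parameters $\ell_i$ and $k'$, and let $G_{i+1}$ be the graph that it returns.
Let $t$ be the first index with $n_t \le s_t$.
We apply Theorem~\ref{thm:dhk} to $G_t$ and $k'$, and let $Z_t$ be the lightest of the resulting sets.
Then, for $i = t-1,\ldots,1$, we obtain $Z_i \subseteq E(G_i)$ from $Z_{i+1}$ as in the third property of Lemma~\ref{lem:round}.
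We return $Z = Z_1$.

By induction, $\tw(G_i/Z_i) \le ck'+2$ for all $i$, and in particular $\tw(G/Z) = \OO(k)$.
By the first two properties of Lemma~\ref{lem:round},
\begin{align*}
w(Z) &\le \sum_{i<t}\left(\frac{w(G_i)}{\ell_i} + \frac{2}{k'}\bigl(w(G_i) - w(G_{i+1})\bigr)\right) + \frac{w(G_t)}{k'} \\
&\le \frac{w(G)}{k'}\left(\sum_{i \ge 1}\frac{1}{i^2} + 2\right) \le \frac{w(G)}{k}.
\end{align*}

For $i<t$, the work on $G_i$, including the construction of $Z_i$, takes time $\OO(s_i^a n_i)$.
After increasing $a$ if necessary, this bound holds also for $i=t$, because $n_t \le s_t$ and $k' \le s_t$.
We have $n_i \le n/(s_1 \cdots s_{i-1})$ and $\sum_{j<i} j^8 \ge (i-1)^9/9$.
There is a constant $a'$, depending only on $a$, so that $ai^8 - (i-1)^9/9 \le a' - i$ for all $i \ge 1$.
The total running time is therefore at most a constant times
\[ \sum_{i \ge 1} \sigma^{ai^8 - (i-1)^9/9}\, n \le \sigma^{a'} n \sum_{i \ge 1}\sigma^{-i} \le 2^{\OO(k^4)} n. \qedhere \]
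\end{proof}

\section{Approximation schemes}
\label{sec:apx}
We now insert Theorem~\ref{thm:contr} into the framework of Klein~\cite{Klein08}.
A \emph{$(1+\eps)$-spanner} of a weighted graph $G$ is a spanning subgraph in which all distances are at most $1+\eps$ times those in $G$.
We denote the weight of a minimum spanning tree of $G$ by $\mst(G)$.

\begin{theorem}[Le and Solomon~\cite{LS23}]
\label{thm:spanner}
For every graph $H$ and every $\eps \in (0,1)$, there are a constant $L$ and an algorithm that, given a connected $n$-vertex $H$-minor-free graph $G$ with positive edge weights, in time $\OO(n)$ returns a $(1+\eps)$-spanner of $G$ of weight at most $L \cdot \mst(G)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:tsp}}
We view a tour as a multiset of edges that forms a connected spanning multigraph with all degrees even.
An optimal tour uses each edge at most twice, and such a multiset can be turned into a closed walk in linear time.
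We denote the minimum weight of a tour of $G$ by $\opt(G)$.

\tspthm*
\begin{proof}
Let $G$ be the input graph, and assume $\eps<1$.
Use Theorem~\ref{thm:spanner} to compute a $(1+\eps/2)$-spanner $G_1$ with $w(G_1) \le L \cdot \mst(G) \le L \cdot \opt(G)$.
Replacing each edge of an optimal tour by a shortest path of $G_1$ shows that $\opt(G_1) \le (1+\eps/2)\,\opt(G)$.

Apply Theorem~\ref{thm:contr} to $G_1$ with $k = \lceil 4L/\eps \rceil$.
It returns a set $Z$ with $w(Z) \le (\eps/4)\,\opt(G)$ so that $G_2 = G_1/Z$ has treewidth $\OO(k)$.
By discarding edges, we may assume that $(V(G),Z)$ is a forest.
Every tour of $G_1$ projects to a tour of $G_2$ of no larger weight, so $\opt(G_2) \le \opt(G_1)$.

We compute a tree decomposition of $G_2$ of width $\OO(k)$ in time $2^{\OO(k)}n$~\cite{Kor21}.
Then we find an optimal tour $C$ of $G_2$ in time $k^{\OO(k)}n$ by the standard dynamic program for connectivity problems (see~\cite[Chapter~7]{book}).
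It chooses a multiplicity in $\{0,1,2\}$ for each edge, and its states record the parities of the degrees in a bag and the partition of the bag into components.

Regard $C$ as a multiset of edges of $G$, and add one copy of each edge of $Z$.
The resulting multigraph is connected and spanning.
Each tree of the forest $(V(G),Z)$ contains an even number of its odd-degree vertices, because the corresponding vertex of $G_2$ has even degree in $C$.
We root each tree and process it from the leaves up, adding a second copy of the edge to the parent whenever the current vertex has odd degree.
Afterwards all non-root vertices have even degree, and hence so do the roots.
We have obtained a tour of $G$ of weight at most
\[ \opt(G_2) + 2w(Z) \le (1+\eps)\,\opt(G). \]
After the construction of the spanner, the algorithm takes time $2^{\OO((L/\eps)^4)}n$, which is linear for fixed $H$ and $\eps$.
\end{proof}

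\subsection{Higher connectivity}
The same three steps give the second application.

\eccor*
\begin{proof}
Assume $\eps<1$, and let $\opt_\kappa(G)$ denote the optimum, which is at least $\mst(G)$.
Let $G_1$ be the spanner from the previous proof.
Replacing each edge of a solution by a path of $G_1$ with the same endpoints does not decrease the number of edges across any cut.
Hence $\opt_\kappa(G_1) \le (1+\eps/2)\,\opt_\kappa(G)$.

Apply Theorem~\ref{thm:contr} to $G_1$ with $k = \lceil 2\kappa L/\eps \rceil$, and let $G_2 = G_1/Z$.
Every cut of $G_2$ corresponds to a cut of $G_1$, so $\opt_\kappa(G_2) \le \opt_\kappa(G_1)$.
An optimal solution uses each edge at most $\kappa$ times, so it is described by $\kappa$ edge sets.
For fixed $\kappa$, the feasibility of such a tuple of sets is expressible in monadic second-order logic.
As $G_2$ has bounded treewidth, an optimal solution for $G_2$ can be found in linear time~\cite{ALS91,Kor21}.

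We add $\kappa$ copies of each edge of $Z$ to this solution.
A cut of $G$ either is crossed by an edge of $Z$ or corresponds to a cut of $G_2$, so the result is $\kappa$-edge-connected.
Its weight is at most $\opt_\kappa(G_2) + \kappa\, w(Z) \le (1+\eps)\,\opt_\kappa(G)$.
\end{proof}

\section{Conclusions}
We showed that a light set of edges whose contraction has bounded treewidth can be found in linear time in every proper minor-closed class.
As a consequence, TSP has a linear-time approximation scheme on all of these classes.

Our algorithm finds one such set.
The parameterized applications of contraction decompositions~\cite{DHK11,BLL24} need a whole partition, because they choose a part that contains few edges of an unknown solution.
Can the partition of Theorem~\ref{thm:dhk} be computed in linear time for every fixed~$k$?

The factor $2^{\OO(k^4)}$ in Theorem~\ref{thm:contr} comes from Lemma~\ref{lem:wclosed}, and we did not try to optimize it.
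A running time of $2^{\OO(k)}n$ or $k^{\OO(1)}n$ would make the contraction step no more expensive than the dynamic programming.
A first question in this direction is whether the factor $2^{c_1k^3}$ in Lemma~\ref{lem:closed} can be replaced by a polynomial in $k$.
The proof of Lemma~\ref{lem:wclosed} would then give $2^{\OO(\ell \log \ell)}|T|$ components.

Finally, for problems with terminals, such as Steiner tree and subset TSP, Theorem~\ref{thm:contr} leaves the construction of a suitable light subgraph as the only step of the framework that is not known to take linear time.

\begin{thebibliography}{99}

\bibitem{ALS91}
S.~Arnborg, J.~Lagergren, and D.~Seese.
Easy problems for tree-decomposable graphs.
\emph{J. Algorithms}, 12(2):308--340, 1991.

\bibitem{AGKKW98}
S.~Arora, M.~Grigni, D.~R. Karger, P.~N. Klein, and A.~Woloszyn.
A polynomial-time approximation scheme for weighted planar graph TSP.
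In \emph{SODA}, 1998.

\bibitem{BLL24}
S.~Bandyapadhyay, W.~Lochet, D.~Lokshtanov, D.~Marx, P.~Misra, D.~Neuen, S.~Saurabh, P.~Tale, and J.~Xue.
Robust contraction decomposition for minor-free graphs and its applications.
arXiv:2412.04145, 2024.

\bibitem{BDT14}
G.~Borradaile, E.~D. Demaine, and S.~Tazari.
Polynomial-time approximation schemes for subset-connectivity problems in bounded-genus graphs.
\emph{Algorithmica}, 68(2):287--311, 2014.

\bibitem{BLW17}
G.~Borradaile, H.~Le, and C.~Wulff-Nilsen.
Minor-free graphs have light spanners.
In \emph{FOCS}, 2017. arXiv:1711.00821.

\bibitem{CW18}
S.~Chechik and C.~Wulff-Nilsen.
Near-optimal light spanners.
\emph{ACM Trans. Algorithms}, 14(3), 2018.

\bibitem{book}
M.~Cygan, F.~V. Fomin, {\L}.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh.
\emph{Parameterized Algorithms}.
Springer, 2015.

\bibitem{DHK11}
E.~D. Demaine, M.~Hajiaghayi, and K.~Kawarabayashi.
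Contraction decomposition in $H$-minor-free graphs and algorithmic applications.
In \emph{STOC}, pages 441--450, 2011.

\bibitem{DHM10}
E.~D. Demaine, M.~Hajiaghayi, and B.~Mohar.
Approximation algorithms via contraction decomposition.
\emph{Combinatorica}, 30(5):533--552, 2010.

\bibitem{Fred87}
G.~N. Frederickson.
Fast algorithms for shortest paths in planar graphs, with applications.
\emph{SIAM J. Comput.}, 16(6):1004--1022, 1987.

\bibitem{GKP95}
M.~Grigni, E.~Koutsoupias, and C.~H. Papadimitriou.
An approximation scheme for planar graph TSP.
In \emph{FOCS}, 1995.

\bibitem{GKR13}
M.~Grohe, K.~Kawarabayashi, and B.~Reed.
A simple algorithm for the graph minor decomposition: Logic meets structural graph theory.
In \emph{SODA}, 2013.

\bibitem{HJ26}
M.~Hajiaghayi and M.~JafariRaviz.
Graph minor decomposition in almost-linear time.
arXiv:2612.02453, 2026.

\bibitem{HKRS97}
M.~R. Henzinger, P.~N. Klein, S.~Rao, and S.~Subramanian.
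Faster shortest-path algorithms for planar graphs.
\emph{J. Comput. Syst. Sci.}, 55(1):3--23, 1997.

\bibitem{Klein08}
P.~N. Klein.
A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights.
\emph{SIAM J. Comput.}, 37(6):1926--1952, 2008.
Preliminary version in FOCS 2005.

\bibitem{KW91}
D.~J. Kleitman and D.~B. West.
Spanning trees with many leaves.
\emph{SIAM J. Discrete Math.}, 4(1):99--106, 1991.

\bibitem{Kor21}
T.~Korhonen.
A single-exponential time 2-approximation algorithm for treewidth.
In \emph{FOCS}, 2021.

\bibitem{KLS26}
T.~Korhonen, D.~Lokshtanov, and S.~Saurabh.
Courcelle's theorem in truly linear FPT.
arXiv:2607.11230, 2026.

\bibitem{LS23}
H.~Le and S.~Solomon.
A unified framework for light spanners.
In \emph{STOC}, 2023.
The linear-time construction for minor-free graphs is in Section~5 of arXiv:2106.15596.

\bibitem{Mader67}
W.~Mader.
Homomorphieeigenschaften und mittlere Kantendichte von Graphen.
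\emph{Math. Ann.}, 174:265--268, 1967.

\bibitem{RW09}
B.~Reed and D.~R. Wood.
A linear-time algorithm to find a separator in a graph excluding a minor.
\emph{ACM Trans. Algorithms}, 5(4), 2009.

\bibitem{TM09}
S.~Tazari and M.~M\"uller-Hannemann.
Shortest paths in linear time on minor-closed graph classes, with an application to Steiner tree approximation.
\emph{Discrete Appl. Math.}, 157(4):673--684, 2009.

\end{thebibliography}

\end{document}
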